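# Singularities and Topology of the Einstein Constraint Set without Constant Mean Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vacuum constraint equations on a closed manifold define a singular phase space that lies outside the reduction theory for proper group actions. We study this space with no assumption on the mean curvature.

In the first part, a lifting theorem for the constraint map is proved. Every source obeying the strict dominant energy condition can be subtracted exactly and continuously in parameters, even at points where the constraint map is not a submersion.

In the second part, this theorem is applied to the singular points. In four spacetime dimensions and for every cosmological constant, Taub's second-order conditions are sufficient for a linearized solution to be tangent to a curve of solutions. Moreover, the solutions without Killing fields are open and dense.

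Finally, the global topology is studied in all dimensions. Apart from data with an everywhere causal Killing field, the constraint set has the weak homotopy type of the open set of data obeying the strict dominant energy condition. For a negative cosmological constant it is weakly contractible.

## 1 Introduction

The solutions of a field theory with gauge symmetry rarely form a manifold. Their space is singular at the symmetric solutions, where a solution of the linearized equations need not approximate any exact solution. This was first seen in general relativity [BD73; Mon75]. Fischer, Marsden and Moncrief [FMM80] and Arms, Marsden and Moncrief [AMM82] considered vacuum spacetimes with a compact Cauchy surface of constant mean curvature (CMC). They showed that the nearby solutions form a quadratic cone, cut out by Taub's second-order conditions. The theory of singular momentum maps [AMM81; SL91] grew out of this work.

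Diez [Die19] and Diez and Rudolph [DR24] have extended singular symplectic reduction to Fréchet manifolds. Their normal form theorems require a proper group action with slices. This covers Yang–Mills–Higgs theory, but not the example from which the subject started. The Einstein constraints are not the momentum map of a group acting on Cauchy data, and Killing fields may generate a non-compact group. The CMC hypothesis is the classical substitute for a slice. It is a real restriction, because some vacuum spacetimes have no CMC Cauchy surface [CIP05]. For a positive cosmological constant it does not even restore compactness, as de Sitter space shows. To our knowledge, three basic questions have remained open on closed manifolds.

1. Are Taub's conditions sufficient for a linearized solution to be tangent to exact solutions?
2. Are the solutions without symmetry dense? Beig, Chruściel and Schoen [BCS05] proved this for constant or almost constant mean curvature and left the general case open.
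3. What is the topology of the space of solutions? Connectedness results are known for classes of asymptotically flat data, see [Mar12].

*We answer the first two questions affirmatively. We reduce the third to a question about an open set of tensor fields, which we settle for a negative cosmological constant.*

In place of a slice we use the quadratic term of the constraint map. A short gravitational wave contributes to the constraints like null dust, and sums of such contributions fill the interior of the light cone. This effect goes back to Isaacson [Isa68], Choquet-Bruhat [Cho69] and Burnett [Bur89]. Exact high-frequency solutions were constructed by Huneau and Luk [HL18] and, for the constraints on $\mathbb R^3$, by Touati [Tou23]. Czimek and Rodnianski [CR22] and Mao, Oh and Tao [MOT23] used quadratic terms to overcome the Killing obstructions to gluing near Minkowski space. Our decomposition of a source into waves follows Nash [Nas54]. Related ideas are Lohkamp's reduction of scalar curvature [Loh99] and the second-order open mapping theorems of control theory [AS96]. What we add is an exact construction on an arbitrary background that is uniform in compact families and in the amplitude, down to amplitude zero. This uniformity lets one theorem answer both the local and the global questions.

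The results are organized as follows.

**Section 3. Lifting of timelike sources.** Let $\Phi$ be the constraint map and let $S$ obey the strict dominant energy condition. Theorem 3.1 solves $\Phi(z_t)=\Phi(z)-t^2S$ for $0\le t\le 1$, with $z_0=z$ and with $z_t$ free of symmetries for $t>0$.

**Section 4. Singularities of the constraint set.** Call a solution exceptional if it has an everywhere causal Killing field. At every other solution, the tangent cone of the constraint set is Taub's cone and $\Phi$ is open. Every compact family of such solutions can be deformed instantly into solutions without symmetry (Theorem 4.1).

**Section 5. Topology of the constraint set.** The non-exceptional solutions have the weak homotopy type of the data obeying the strict dominant energy condition (Theorem 5.1). For a negative cosmological constant, the whole constraint set is weakly contractible (Corollary 5.2).

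**Section 6. Application: Einstein's equation in four dimensions.** Exceptional solutions occur only in flat static spacetimes. These are covered by the classical theory, so the first two questions are answered without any hypothesis (Theorem 6.2).

## 2 Problems without properness. The setting

Let $\Sigma$ be a closed connected manifold of dimension $n\ge3$ and let $\Lambda\in\mathbb R$. The phase space $\mathcal P$ consists of the pairs $z=(g,k)$, where $g$ is a smooth Riemannian metric and $k$ is a smooth symmetric 2-tensor. It is a convex open subset of a Fréchet space. With $\mathcal Y=C^\infty(\Sigma)\oplus\Omega^1(\Sigma)$, the *constraint map* $\Phi=(\mu,J)\colon\mathcal P\to\mathcal Y$ is given by

$$\mu=\tfrac12\big(R_g-|k|^2+(\operatorname{tr}k)^2\big)-\Lambda,\qquad J=\operatorname{div}k-\mathrm d\operatorname{tr}k. \tag{2.1}$$

Its zero set $\mathcal C$ is the *constraint set*. A pair $\xi=(N,X)$, consisting of a function and a vector field, is paired with $S=(S_0,S_1)\in\mathcal Y$ by

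$$\langle\xi,S\rangle=\int_\Sigma\big(NS_0+S_1(X)\big)\,\mathrm{vol}_g .$$

**Definition 2.1** A *Killing initial datum* (KID) at $z$ is a pair $\xi$ annihilating the image of $\mathrm T_z\Phi$. The point $z$ is *regular* if it has no non-zero KID. It is *exceptional* if it has a non-zero KID with $N\ge|X|$ everywhere. An element $S\in\mathcal Y$ is *timelike* at $z$ if $S_0>|S_1|_g$ everywhere. ◊

For $z\in\mathcal C$, the KIDs correspond to the Killing fields of the vacuum development of $z$, with $N$ and $\pm X$ the normal and tangential parts [Mon75]. We write $\mathcal C^{\mathrm{reg}}\subseteq\mathcal C'\subseteq\mathcal C$ for the sets of regular and of non-exceptional solutions. The *strict dominant energy condition* defines the open set

$$\mathcal D=\{z\in\mathcal P:\ \Phi(z)\text{ is timelike at }z\}.$$

Let $LW$ denote the trace-free part of the Lie derivative of $g$ along a vector field $W$.

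**Lemma 2.2** *The space of KIDs at $z$ is finite-dimensional, and every distribution annihilating $\operatorname{Im}\mathrm T_z\Phi$ is smooth. The image of $\mathrm T_z\Phi$ is the annihilator of the KIDs. Regularity is an open condition.* ◊

*Proof.* The operator $(\psi,W)\mapsto\mathrm T_z\Phi(2\psi g,\psi k+LW)$ has principal part $\big(-(n-1)\Delta\psi,\operatorname{div}LW\big)$, so it is elliptic. Its image is closed, has finite codimension and has a smooth annihilator. The larger space $\operatorname{Im}\mathrm T_z\Phi$ inherits these properties. The same argument applies to Sobolev completions, where regularity means surjectivity of a bounded operator depending continuously on $z$. □

**Lemma 2.3** *A point $z$ is non-exceptional if and only if $\operatorname{Im}\mathrm T_z\Phi$ contains a timelike element. If $\Lambda\neq0$, then $\mathcal C'=\mathcal C$.* ◊

*Proof.* The timelike elements form an open convex cone. By the Hahn–Banach theorem, this cone misses $\operatorname{Im}\mathrm T_z\Phi$ if and only if some KID is positive on it. A non-zero $\xi$ is positive on the cone exactly when $N\ge|X|$. For the second claim, note that

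$$\Phi(c^2g,ck)=\big(c^{-2}(\mu+\Lambda)-\Lambda,\;c^{-1}J\big). \tag{2.2}$$

Thus $\mathrm T_z\Phi(2g,k)=(-2\Lambda,0)$ for $z\in\mathcal C$, and this element or its negative is timelike. □

**Lemma 2.4** *Let $Z\subseteq\mathcal C'\cup\mathcal D$ be compact and let $Z_0=Z\cap\mathcal C'$. There is a continuous map $\zeta$ from $Z$ to the model space of $\mathcal P$ such that*

$$z+\sigma\zeta(z)\in\mathcal D\qquad\text{for } z\in Z,\ 0<\sigma\le1 .$$

*For $z\in Z_0$ one has $\Phi(z+\sigma\zeta(z))=\sigma S(z,\sigma)$, where $S$ is continuous on $Z_0\times[0,1]$ and $S(z,\sigma)$ is timelike at $z+\sigma\zeta(z)$.* ◊

*Proof.* Being timelike is an open and convex condition. Hence Lemma 2.3 and a partition of unity give a continuous $\zeta_0$ on $Z$ such that $\mathrm T_z\Phi(\zeta_0(z))$ is timelike for $z\in Z_0$. Write $\Phi(z+\sigma\zeta_0(z))=\Phi(z)+\sigma S(z,\sigma)$ with $S$ continuous.

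Let $\rho=\mu-|J|_g$. For $z$ near $Z_0$ and small $\sigma\ge 0$, the triangle inequality gives

$$\rho(z+\sigma\zeta_0(z))\ge\rho(z)+\sigma\big(c-C|J(z)|\big)$$

with constants $c,C>0$. We have $\rho\ge0$ on $Z$ and $J=0$ on $Z_0$. So the right-hand side is positive for $\sigma>0$ on a smaller open neighborhood of $Z_0$. The rest of $Z$ is a compact subset of the open set $\mathcal D$. Therefore a small multiple of $\zeta_0$ has the required properties. □

## 3 Lifting of timelike sources

Fix $p>2n$. We use the Bessel potential spaces $H^{s,p}$, for which $H^{3/2,p}\subseteq C^1$.

**Theorem 3.1** (Lifting Theorem) *Let $\mathcal K\subseteq\mathcal P\times\mathcal Y$ be a compact set of pairs $(z,S)$ with $S$ timelike at $z$, and let $\delta>0$. There is a continuous map $\Psi\colon\mathcal K\times[0,1]\to\mathcal P$ such that $z'=(g',k')=\Psi(z,S,t)$ has the following properties:*

*(i) $\Phi(z')=\Phi(z)-t^2S$.*

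*(ii) $\|z'-z\|_{C^m}\le C_{m,\varepsilon}\,t^{1-\varepsilon}$ for all $m\in\mathbb N$ and $0<\varepsilon<1$. In particular, $z'=z$ for $t=0$.*

*(iii) $z'$ is regular for $t>0$.*

*(iv) $\|g'-g\|_{C^0}+\|k'-k\|_{H^{-1/2,p}}\le\delta$, and $\|g'-g\|_{C^1}+\|k'-k\|_{C^0}$ is bounded independently of $\delta$.* ◊

We will add a wave of amplitude $t$ and frequency $\lambda$ to $z$, and then remove the error by a conformal correction. The correction has a finite-dimensional cokernel, which is compensated by changing the profile of the wave. Throughout this section, constants are uniform in $(z,S)\in\mathcal K$, in $t\in[0,1]$ and in $\lambda$.

### 3.1 Conformal correction

Put $(\mu^*,J^*)=\Phi(z)-t^2S$. For $z_1=(g_1,k_1)\in\mathcal P$ and $v=(\psi,W)$, define

$$z_1^v=\big(e^{2\psi}g_1,\;e^{\psi}(k_1+LW)\big),$$

where $L$ still refers to the background metric $g$. Set

$$\mathcal F(z_1,v)=\Big(e^{2\psi}\big(\mu(z_1^v)-\mu^*\big),\;e^{\psi}\big(J(z_1^v)-J^*\big)\Big).$$

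Write $\hat k=k_1+LW$. By the conformal transformation rules, the two components of $\mathcal F$ are

$$\begin{aligned}
&\mu(g_1,\hat k)-(n-1)\Delta_{g_1}\psi-\tfrac{(n-1)(n-2)}2|\mathrm d\psi|^2_{g_1}+\Lambda-e^{2\psi}(\Lambda+\mu^*),\\
&J(g_1,\hat k)+(n-1)\,\hat k(\nabla^{g_1}\psi,\cdot)-e^\psi J^*.
\end{aligned}$$

Expanding in $v$, we obtain

$$\mathcal F(z_1,v)=\Phi(z_1)-\Phi(z)+t^2S+P_{z_1}v+Q_{z_1}(v). \tag{3.1}$$

The formulas above show two structural properties.

- **(P)** The operator $P_{z_1}$ is linear of second order. Its leading coefficients are smooth functions of $g_1$. Its other coefficients are smooth in $g_1$ and affine in $(\partial g_1,k_1)$.
- **(Q)** The term $Q_{z_1}(v)$ is a smooth pointwise function of $(g_1,v,\partial v)$ that vanishes to second order in $(v,\partial v)$.

In particular, second derivatives of $g_1$ and first derivatives of $k_1$ enter only through $\Phi(z_1)$.

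Let $P=P_z$. These operators are elliptic and depend continuously on $(z,S,t)$. By compactness, there is a finite-dimensional subspace $V\subseteq\mathcal Y$ with $\operatorname{Im}P+V=\mathcal Y$ for all parameter values. Fix $L^2$ inner products and let $\Pi$ be the orthogonal projection onto $V$.

The operator $PP^*+\Pi$ is elliptic, self-adjoint and injective. Its inverse $G$ maps $H^{s,p}$ to $H^{s+4,p}$ for every $s$, continuously in the parameters, and satisfies

$$P\,(P^*G)+\Pi G=\mathrm{id}. \tag{3.2}$$

### 3.2 Gravitational waves

We call a family of tensor fields *oscillating* if it is a finite sum of terms $b\,e^{\mathrm i\lambda\phi}$ of the following kind. The phase $\phi$ belongs to a fixed finite list. The field $b$ is supported in a fixed compact set on which $\mathrm d\phi\ne0$, and it is bounded in every $C^m$ uniformly in all parameters.

**Lemma 3.2** *Let $c$ be oscillating and let $c'$ be of class $C^1$. Then:*

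*(i) $\|cu\|_{H^{-1/2,p}}\le C\lambda^{-1/2}\|u\|_{H^{1/2,p}}$.*

*(ii) $\int cf=O(\lambda^{-m})$ for every $m$, uniformly for $f$ in a bounded subset of $C^\infty$.*

*(iii) $\|c'u\|_{H^{-1/2,p}}\le C\|c'\|_{C^0}^{1/2}\|c'\|_{C^1}^{1/2}\|u\|_{H^{-1/2,p}}$.* ◊

*Proof.* Write $e^{\mathrm i\lambda\phi}=(\mathrm i\lambda)^{-1}Y(e^{\mathrm i\lambda\phi})$, where $Y$ is a vector field with $\mathrm d\phi(Y)=1$. One integration by parts shows that multiplication by $c$ has norm $O(\lambda^{-1})$ from $H^{1,p}$ to $H^{-1,p}$. It has norm $O(1)$ on $L^p$, so interpolation gives (i). Repeated integration by parts gives (ii). For (iii), interpolate between multiplication on $L^p$ and on $H^{-1,p}$. □

**Lemma 3.3** *There is $r_0>0$ with the following property. For $(z,S)\in\mathcal K$, for $s\in V$ with $|s|\le r_0$ and for large $\lambda$, there is a pair $w=(h,\kappa)$ of symmetric tensors such that $\lambda h$ and $\kappa$ are oscillating and*

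$$\Phi(z+tw)=\Phi(z)-t^2(S+s)+tE_1+t^2E_2. \tag{3.3}$$

*Here $E_1$ is oscillating, and $E_2$ is the sum of an oscillating term and a term of size $O(\lambda^{-1})$ in $C^0$. The pair $w$ is continuous in all parameters and smooth in $s$. The derivatives of $w$, $E_1$ and $E_2$ with respect to $s$ have the same form.* ◊

*Proof.* For a non-zero covector $\nu$, put

$$\ell(g,\nu)=\tfrac18\big(|\nu|_g^2,\ |\nu|_g\,\nu\big).$$

These elements fill the boundary of the timelike cone, apart from its vertex. Every timelike element is a combination, with positive coefficients, of $n+1$ linearly independent elements of this form. To see this, move it to the axis of the cone by a Lorentz transformation and take the vertices of a regular simplex.

Consider the finite-dimensional manifold of triples $(x,g_x,S_x)$ with $S_x$ timelike. The values of the elements of $\mathcal K$ form a compact subset $B$ of it. Near a point of $B$, extend the $n+1$ covectors to differentials of functions that are linear in a chart of $\Sigma$. The coefficients remain smooth and positive nearby. Now use a partition of unity of the form $\sum\chi^2=1$. This yields finitely many linear functions $\phi_j$ on charts $U_j$ and smooth functions $a_j$, with compact supports lying over $U_j$, such that

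$$S_x=\sum_j a_j(x,g_x,S_x)^2\,\ell(g_x,\mathrm d\phi_j) \tag{3.4}$$

on a neighborhood of $B$. Replacing $(\phi_j,a_j)$ by $(c_j\phi_j,a_j/c_j)$ with $c_j>0$ preserves (3.4). We may therefore assume that $\mathrm d\phi_i\neq\pm\mathrm d\phi_j$ for $i\ne j$ wherever the projected supports meet.

On $U_j$, the Gram–Schmidt process yields a $g$-orthonormal coframe $(\theta^1,\dots,\theta^n)$ with $\theta^1=\mathrm d\phi_j/|\mathrm d\phi_j|$. Put $e_j=2^{-1/2}(\theta^2\otimes\theta^2-\theta^3\otimes\theta^3)$. Evaluate $a_j$ at $(x,g_x,S_x+s_x)$ and define

$$h=\frac1\lambda\sum_ja_je_j\cos(\lambda\phi_j),\qquad \kappa=-\frac12\sum_ja_j|\mathrm d\phi_j|\,e_j\sin(\lambda\phi_j).$$

Give weight one to a derivative and weight one to $k$. Every term of $\Phi$ then has weight at most two. Hence the $m$-th derivative of $\Phi$, evaluated on $m$ copies of $w$, is $O(\lambda^{2-m})$ in $C^0$. We examine the Taylor expansion in $t$ order by order.

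The linear term is $E_1=\mathrm T_z\Phi(w)$. Its part of order $\lambda$ comes from $\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h$ and from $\operatorname{div}\kappa-\mathrm d\operatorname{tr}\kappa$. This part vanishes, because $e_j$ is trace-free and $e_j(\nabla\phi_j,\cdot)=0$. Thus $E_1$ is oscillating. The Taylor remainder after the quadratic term is $O(t^3\lambda^{-1})$.

Up to $O(\lambda^{-1})$, the quadratic term is a sum of terms with phases $\pm\phi_i\pm\phi_j$. These are oscillating, except when $i=j$ and the signs are opposite. In these remaining terms all derivatives fall on the exponentials. At a given point they therefore depend only on the values of $g$, $a_j$, $e_j$ and $\mathrm d\phi_j$, and we may compute them for a single plane wave on flat space.

For this purpose, consider the metric

$$\mathrm dx_1^2+e^{2\beta}\mathrm dx_2^2+e^{-2\beta}\mathrm dx_3^2+\mathrm dx_4^2+\dots+\mathrm dx_n^2,\qquad\beta=\beta(x_1),$$

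and let $k$, viewed as an endomorphism, be $\operatorname{diag}(0,\beta',-\beta',0,\dots,0)$. The scalar curvature is $-2\beta'^2$, and

$$\mu+\Lambda=-2\beta'^2,\qquad J=-2\beta'^2\,\mathrm dx_1 .$$

Take $\phi=cx_1$ with $c>0$ and $\beta=a\cos(\lambda\phi)/(2\sqrt2\,\lambda)$. These data agree with our wave up to periodic terms of order $\lambda^{-2}$ in $g$ and of order $\lambda^{-1}$ in $k$. At order one, such terms contribute only derivatives of periodic functions, which have mean zero. The mean of $2\beta'^2$ is $a^2c^2/8$.

Hence the non-oscillating part of the quadratic term is $-\sum_j a_j^2\,\ell(g,\mathrm d\phi_j)$. By (3.4), this equals $-(S+s)$. Finally, differentiation with respect to $s$ affects only the amplitudes $a_j$, so it preserves the form of all terms. □

### 3.3 Proof of the Lifting Theorem

Let $z_1=z+tw$ and $K=P_{z_1}-P$. By (3.1) and (3.3), the equation $\Phi(z_1^v)=\Phi(z)-t^2S$ takes the form

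$$Pv-t^2s+\mathcal E(v,s)=0,\qquad \mathcal E=tE_1+t^2E_2+Kv+Q_{z_1}(v). \tag{3.5}$$

We seek $v\in H^{3/2,p}$ and $s\in V$, and we measure $\mathcal E$ in $H^{-1/2,p}$.

**Step 1: Estimates.** By (P), the leading coefficients of $K$ are $O(t\lambda^{-1})$ in $C^0$ and $O(t)$ in $C^1$. Each lower-order coefficient is $t$ times an oscillating term, up to $O(t\lambda^{-1})$ in $C^0$. Lemma 3.2 and (Q) therefore give

$$\|E_1\|+\|E_2\|\le C\lambda^{-1/2},\qquad\|Kv\|\le Ct\lambda^{-1/2}\|v\|,\qquad\|Q_{z_1}(v)\|\le C\|v\|^2 \tag{3.6}$$

for $\|v\|\le1$. The same bounds hold for the derivatives with respect to $s$. The derivative of $Q_{z_1}$ with respect to $v$ has norm $O(\|v\|)$.

The components of $\Pi GE_1$ are the inner products of $E_1$ with $Gf$, where $f$ runs through a basis of $V$. The sections $Gf$ are bounded in $C^\infty$. By Lemma 3.2 (ii), there is a continuous strictly decreasing function $\eta>0$, decaying faster than every power of $\lambda$, such that

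$$|\Pi GE_1|+|\partial_s\Pi GE_1|\le\eta(\lambda)/\lambda. \tag{3.7}$$

**Step 2: Solution.** Let $t>0$ and write $v=t\bar v$. By (3.2), every fixed point of

$$\mathcal R(\bar v,s)=\big(-t^{-1}P^*G\,\mathcal E(t\bar v,s),\ \ t^{-2}\,\Pi G\,\mathcal E(t\bar v,s)\big)$$

solves (3.5). Assume that $\eta(\lambda)\le t$. On the ball $\|\bar v\|+|s|\le r$, the bounds (3.6) and (3.7) give

$$\|\mathcal R\|\le C\big(\lambda^{-1/2}+\|\bar v\|^2\big),\qquad\|\mathrm T\mathcal R\|\le C\big(\lambda^{-1/2}+r\big).$$

Fix a small $r\le r_0$ and then a large $\lambda_0$. For $\lambda\ge\lambda_0$, the map $\mathcal R$ is a contraction of the ball with constant $1/2$. Its fixed point has norm $O(\lambda^{-1/2})$ and depends continuously on the parameters.

Let $\lambda(t)$ be the least $\lambda\ge\lambda_0$ with $\eta(\lambda)\le t$. This function is continuous on $(0,1]$. Since $\eta$ decays rapidly, $\lambda(t)=O(t^{-\varepsilon})$ for every $\varepsilon>0$.

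Define $\Psi(z,S,t)=z_1^v$ with $\lambda=\lambda(t)$, and put $\Psi(z,S,0)=z$. Then (i) holds. Since $\|v\|_{C^1}=O(t\lambda^{-1/2})$ and $\kappa$ is oscillating, (iv) holds once $\lambda_0$ is large enough.

**Step 3: Smoothness.** Write (3.5) as

$$P_{z_1}v=t^2s-tE_1-t^2E_2-Q_{z_1}(v).$$

For large $\lambda_0$, the operator $P_{z_1}$ is uniformly elliptic. Its leading coefficients are uniformly Lipschitz and its other coefficients are uniformly bounded. The right-hand side is $O(t)$ in $C^0$, so $\|v\|_{H^{2,p}}\le Ct$.

All derivatives of the coefficients, of $E_1$ and of $E_2$ are bounded by powers of $\lambda$. Differentiating the equation, we find inductively that $v$ is smooth and that

$$\|z'-z\|_{C^m}\le C_m\,t\,\lambda(t)^{N_m}$$

for suitable exponents $N_m$. This proves (ii), and hence continuity at $t=0$. For $t>0$, continuity of $v$ in $H^{3/2,p}$ and the uniform higher bounds give continuity in $C^\infty$ by interpolation.

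**Step 4: Absence of symmetries.** Let $t>0$ and $y\in H^{-1/2,p}$. Consider the linear equations

$$\dot v=P^*G\big(y-\mathrm T\mathcal E(\dot v,\dot s)\big),\qquad -t^2\dot s=\Pi G\big(y-\mathrm T\mathcal E(\dot v,\dot s)\big).$$

They have a solution, because $\|\mathrm T\mathcal R\|\le1/2$. By (3.2), the derivative of the left-hand side of (3.5) with respect to $(v,s)$ is thus surjective.

At a solution, this derivative is the composition of three maps: the derivative of $(v,s)\mapsto z_1^v$, the map $\mathrm T_{z'}\Phi$, and multiplication by $(e^{2\psi},e^\psi)$. Hence $\operatorname{Im}\mathrm T_{z'}\Phi$ is dense in $H^{-1/2,p}$. A KID at $z'$ is smooth and annihilates this image, so it vanishes. This proves (iii) and completes the proof of Theorem 3.1. □

## 4 Singularities of the constraint set

A solution $u\in\operatorname{Ker}\mathrm T_z\Phi$ of the linearized constraints at $z\in\mathcal C$ satisfies *Taub's conditions* if

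$$\big\langle\xi,\mathrm T^2_z\Phi(u,u)\big\rangle=0\qquad\text{for every KID }\xi. \tag{4.1}$$

We call $u$ *integrable* if there is a continuous curve $\tau\mapsto z_\tau$ in $\mathcal C$ with $z_0=z$ that is differentiable at $\tau=0$ with derivative $u$. Limits are taken in $C^\infty$. Pairing the Taylor expansion of $\Phi(z_\tau)=0$ with $\xi$ shows that (4.1) is necessary for integrability.

**Theorem 4.1** (Structure of the singularities) *For non-exceptional solutions, the following holds:*

*(i) A linearized solution at $z\in\mathcal C'$ is integrable if and only if it satisfies Taub's conditions. The curve can be chosen such that $z_\tau$ is regular for $\tau\neq0$.*

*(ii) The map $\Phi$ sends every neighborhood of $z\in\mathcal C'$ onto a neighborhood of $0$ in $\mathcal Y$.*

*(iii) For every compact $Z\subseteq\mathcal C'$, there is a homotopy $H\colon Z\times[0,1]\to\mathcal C'$ with $H(z,0)=z$ and $H(z,t)\in\mathcal C^{\mathrm{reg}}$ for $t>0$.*

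*In particular, $\mathcal C^{\mathrm{reg}}$ is open and dense in $\mathcal C'$, and its inclusion is a weak homotopy equivalence.* ◊

*Proof.* For (i) and (ii), use Lemma 2.3 to choose $\zeta$ such that $S=\mathrm T_z\Phi(\zeta)$ is timelike.

(i) Assume (4.1). By Lemma 2.2, there is $u_2$ with $\mathrm T_z\Phi(u_2)=-\mathrm T^2_z\Phi(u,u)$. Put

$$\tilde z_\tau=z+\tau u+\tfrac12\tau^2u_2+|\tau|^{5/2}\zeta .$$

By Taylor's formula, $\Phi(\tilde z_\tau)=|\tau|^{5/2}S_\tau$, where $S_\tau$ is continuous in $\tau$ and $S_0=S$. For $\tau$ in a small closed interval, the pairs $(\tilde z_\tau,S_\tau)$ form a compact set to which Theorem 3.1 applies. The curve

$$z_\tau=\Psi\big(\tilde z_\tau,S_\tau,|\tau|^{5/4}\big)$$

lies in $\mathcal C$ and is regular for $\tau\ne0$. By Theorem 3.1 (ii), we have $z_\tau=z+\tau u+O(|\tau|^{6/5})$ in every $C^m$.

(ii) Let $y_j\to0$ in $\mathcal Y$. By a diagonal argument, there are positive numbers $t_j\to0$ with $t_j^{-2}y_j\to0$. Then

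$$S_j=t_j^{-2}\big(\Phi(z+t_j^2\zeta)-y_j\big)\longrightarrow S .$$

The pairs $(z+t_j^2\zeta,S_j)$ with $j$ large, together with $(z,S)$, form a compact set as in Theorem 3.1. The points $z_j=\Psi(z+t_j^2\zeta,S_j,t_j)$ converge to $z$ and satisfy $\Phi(z_j)=y_j$. Since $\mathcal Y$ is metrizable, (ii) follows.

(iii) With $\zeta$ and $S$ as in Lemma 2.4, put

$$H(z,t)=\Psi\big(z+t^2\zeta(z),\,S(z,t^2),\,t\big).$$

This is a solution, and it is regular for $t>0$. The homotopy $H$ deforms every map $(D^m,S^{m-1})\to(\mathcal C',\mathcal C^{\mathrm{reg}})$, through maps of pairs, into $\mathcal C^{\mathrm{reg}}$. Hence all relative homotopy sets are trivial. Openness is part of Lemma 2.2. □

**Example 4.2** Every Cauchy surface of de Sitter space carries non-exceptional data, because $\Lambda>0$. Hence a linearized perturbation is integrable exactly when its Taub charges for $\mathfrak{so}(n+1,1)$ vanish. Moreover, every sufficiently small source occurs for some nearby data, although the linearized constraints require the charges of the source to vanish. ◊

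## 5 Topology of the constraint set

Theorem 4.1 uses the Lifting Theorem for small $t$ only. We now use it up to $t=1$.

**Theorem 5.1** (Homotopy type of the constraint set) *The inclusions*

$$\mathcal C^{\mathrm{reg}}\ \hookrightarrow\ \mathcal C'\ \hookrightarrow\ \mathcal C'\cup\mathcal D\ \hookleftarrow\ \mathcal D$$

*are weak homotopy equivalences.* ◊

*Proof.* The first inclusion was treated in Theorem 4.1. By Lemma 2.4, every compact subset of $\mathcal C'\cup\mathcal D$ can be pushed instantly into $\mathcal D$. This settles the third inclusion.

For the second inclusion, let $f\colon(D^m,S^{m-1})\to(\mathcal C'\cup\mathcal D,\mathcal C')$ be continuous. Apply Lemma 2.4 to its image. Attach a collar $S^{m-1}\times[0,1]$ to $D^m$ along $S^{m-1}\times\{1\}$, and define

$$\tilde f=f+\zeta\circ f\quad\text{on }D^m,\qquad \tilde f(y,\sigma)=f(y)+\sigma\zeta(f(y))\quad\text{on the collar}.$$

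Scaling $\zeta$ to zero and collapsing the collar shows that $\tilde f$ represents the same relative homotopy class as $f$.

By Lemma 2.4, we have $\Phi\circ\tilde f=t^2S$, where $S$ is continuous and timelike on the entire enlarged disc. Here $t=1$ on $D^m$ and $t=\sqrt\sigma$ on the collar. By compactness, there is $\delta>0$ such that $S$ stays timelike when the metric is changed by at most $\delta$ in $C^0$. Apply Theorem 3.1 with this $\delta$ and set

$$f_\theta=\Psi(\tilde f,S,\theta t),\qquad0\le\theta\le1 .$$

Then $f_0=\tilde f$ and $\Phi\circ f_\theta=(1-\theta^2)t^2S$. The homotopy is stationary on the boundary, where $t=0$. In the interior it lies in $\mathcal D$ for $\theta<1$ and in $\mathcal C^{\mathrm{reg}}$ for $\theta=1$. Thus the class of $f$ is trivial. □

**Corollary 5.2** *For every closed connected $\Sigma$ of dimension $n\ge3$, the following holds:*

*(i) If $\Lambda<0$, then $\mathcal C$ and $\mathcal C^{\mathrm{reg}}$ are weakly contractible. In particular, any two solutions are joined by a path of solutions.*

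*(ii) The weak homotopy type of $\mathcal C'$ is the same for all $\Lambda\ge0$.* ◊

*Proof.* Let $\varrho(z)=\min_\Sigma(\mu+\Lambda-|J|_g)$. This continuous function does not depend on $\Lambda$, and the set $\mathcal D=\mathcal D_\Lambda$ equals $\{\varrho>\Lambda\}$. By (2.2), the scaling $(g,k)\mapsto(c^2g,ck)$ multiplies $\varrho$ by $c^{-2}$.

Let $\Lambda<0$. The scalings with $c\ge1$ preserve $\mathcal D_\Lambda$, and for large $c$ they move any given compact subset of $\mathcal P$ into $\mathcal D_\Lambda$. So $\mathcal D_\Lambda$ is weakly homotopy equivalent to the convex set $\mathcal P$. Moreover, $\mathcal C=\mathcal C'$ by Lemma 2.3.

For $\Lambda>0$, the scalings with $c\le1$ show in the same way that $\mathcal D_\Lambda\hookrightarrow\mathcal D_0$ is a weak homotopy equivalence. Both claims now follow from Theorem 5.1. □

The topology of $\mathcal D_0$ has been studied by index theory, see [Glö24]. By Theorem 5.1, such results apply to vacuum data as well.

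Taking $S=\Phi(z)$ and $t=1$ in Theorem 3.1 also gives a converse to Burnett's compactness conjecture [Bur89] at the level of the constraints, without any smallness assumption.

**Corollary 5.3** *For every $(g,k)\in\mathcal D$, there is a sequence of regular vacuum data $(g_j,k_j)$, bounded in $C^1\times C^0$, such that $g_j\to g$ uniformly and $k_j\to k$ in the sense of distributions.* ◊

## 6 Application: Einstein's equation in four dimensions

Let $n=3$. It remains to understand the exceptional solutions. We use a theorem of Bartnik [Bar88, Theorem 4.1]: a globally hyperbolic vacuum spacetime with $\Lambda=0$ and compact Cauchy surfaces has a CMC Cauchy surface, provided that the complement of $I^+(q)\cup I^-(q)$ is compact for some point $q$.

**Proposition 6.1** *Let $z\in\mathcal C$ be exceptional. Then $\Lambda=0$, and $z$ is induced on a Cauchy surface of $(\mathbb R\times\Sigma,-\mathrm d\tau^2+g_0)$ for a flat metric $g_0$. Every CMC Cauchy surface of this spacetime is totally geodesic.* ◊

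*Proof.* By Lemma 2.3, $\Lambda=0$. Let $\xi$ be the Killing field of a non-zero KID with $N\ge|X|$.

Suppose that $N$ vanishes at some point. Then $N$ and $X$ vanish there to second order. Since $\nabla\xi$ is skew, both $\xi$ and $\nabla\xi$ vanish at this point, which forces $\xi=0$. Hence $N>0$.

The flow of $\xi$ therefore identifies a neighborhood of $\Sigma$ with part of $M=\mathbb R\times\Sigma$, carrying a $\tau$-independent vacuum metric for which $\xi=\partial_\tau$ is causal. Since $\Sigma$ is compact, $M$ is a globally hyperbolic development of $z$.

**Step 1: The length of $\xi$ is constant.** For this step we may pass to the orientation cover. The form $F=\mathrm d\xi^\flat$ is a $\xi$-invariant solution of Maxwell's equations. The form $\mathsf E=\iota_\xi F=-\mathrm d\langle\xi,\xi\rangle$ is exact, and $\mathsf B=\iota_\xi{*F}$ is closed.

The flux through $\Sigma$ of the energy current of $F$ with respect to $\xi$ is a constant multiple of

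$$\int_\Sigma\big(\mathsf E\wedge *F-\mathsf B\wedge F\big).$$

Both terms of the integrand are exact, so the flux vanishes. In terms of the electric and magnetic fields $e,b$ on $\Sigma$, the flux density is

$$\tfrac12N\big(|e|^2+|b|^2\big)\pm\langle X,e\times b\rangle\ \ge 0 .$$

Hence it vanishes identically. At each point, either $F=0$, or $F$ is a null field with principal direction $\xi$. In both cases $\mathsf E=\mathsf B=0$. Thus $\langle\xi,\xi\rangle$ is constant and $\xi^\flat\wedge\mathrm d\xi^\flat=0$.

**Step 2: If $\xi$ is null, then $\xi^\flat$ is closed.** Locally $\xi^\flat=e^{2\varphi}\mathrm du$, and there are coordinates with $\xi=\partial_v$ in which the metric reads

$$2e^{2\varphi}\,\mathrm du\,\mathrm dv+A\,\mathrm du^2+2A_i\,\mathrm du\,\mathrm dx^i+\gamma_{ij}\,\mathrm dx^i\mathrm dx^j .$$

All coefficients are independent of $v$. Substitute $(u_0+\varepsilon u,v/\varepsilon)$ for $(u,v)$ and let $\varepsilon\to0$. The limit is the warped product $2e^{2\varphi}\mathrm du\,\mathrm dv+\gamma$, with $\varphi$ and $\gamma$ frozen at $u_0$. It is Ricci-flat, which means that on each surface $u=u_0$

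$$\operatorname{Ric}_\gamma=2\big(\nabla^2\varphi+\mathrm d\varphi\otimes\mathrm d\varphi\big),\qquad\Delta\varphi=-2|\mathrm d\varphi|^2 .$$

The function $\sigma=|\mathrm d\varphi|_\gamma^2$ is globally defined on $\Sigma$, because $\varphi$ is determined up to a function of $u$. Bochner's formula on these surfaces gives

$$\tfrac12\Delta\sigma=|\nabla^2\varphi|^2-\langle\mathrm d\sigma,\mathrm d\varphi\rangle+2\sigma^2 .$$

At a maximum of $\sigma$, this forces $\sigma=0$. So $\varphi$ depends only on $u$, and $\mathrm d\xi^\flat=0$.

**Step 3: There is a CMC Cauchy surface.** Let $q\in M$. We claim that $I^+(q)$ projects onto $\Sigma$. If $\xi$ is timelike, every curve in $\Sigma$ lifts to a future-directed timelike curve, by adding a large multiple of $\xi$ to its velocity.

If $\xi$ is null, this works for curves on which the form $\vartheta=\xi^\flat|_{\mathrm T\Sigma}$ is negative. This form is closed and nowhere zero. On the universal cover of $\Sigma$, write $\vartheta=-\mathrm du$. The flow of a vector field on $\Sigma$ with $\vartheta=-1$ identifies the cover with the product of $\mathbb R$ and a connected level set of $u$. Since $\vartheta$ is not exact, every point has lifts on which $u$ is arbitrarily large. Hence any two points of $\Sigma$ are joined by a curve on which $\vartheta<0$. This proves the claim.

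The set $I^+(q)$ is open and is preserved by the forward flow of $\xi$. By compactness of $\Sigma$, it contains $\{\tau\ge\tau_1\}$ for some $\tau_1$. The same argument applies to the past. Bartnik's theorem therefore gives a CMC Cauchy surface, with data $(g_0,k_0)$.

**Step 4: Flatness.** The lapse $N_0>0$ of $\xi$ on a CMC Cauchy surface satisfies $\Delta N_0=|k_0|^2N_0$. Integration gives $k_0=0$, so $N_0$ is constant. The KID equation $\nabla^2N_0=N_0\operatorname{Ric}_{g_0}$ then shows that $g_0$ is Ricci-flat, hence flat.

The maximal development of $(g_0,0)$ is the static product, and it contains $M$. The same lapse identity, applied to the time translation of the static product, proves the last assertion. □

In summary, we obtain the following.

**Theorem 6.2** (Singularities of the vacuum equations) *Let $\Sigma$ be a closed connected 3-manifold and let $\Lambda\in\mathbb R$. Then the following holds:*

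*(i) A solution of the linearized constraints at any $z\in\mathcal C$ is integrable if and only if it satisfies Taub's conditions.*

*(ii) The solutions whose development has no non-zero Killing field form an open and dense subset of $\mathcal C$.*

*(iii) If $\Lambda\ne0$ or if $\Sigma$ admits no flat metric, then $\mathcal C$ is weakly homotopy equivalent to $\mathcal D$.* ◊

*Proof.* Statement (iii) follows from Theorem 5.1 and Proposition 6.1. By Theorem 4.1, it suffices to consider an exceptional $z$ in (i) and (ii).

(i) By Proposition 6.1, we have $\Lambda=0$ and the development has a compact CMC Cauchy surface. For such spacetimes, Arms, Marsden and Moncrief [AMM82] proved that a linearized solution is tangent to a curve of exact solutions if and only if Taub's conserved quantities vanish. On any Cauchy surface, these quantities are given by (4.1), see [Mon76].

(ii) We approximate $z$ by non-exceptional solutions. Start on the flat slice $(g_0,0)$. Choose a non-zero transverse traceless tensor $\sigma$, normalized so that $|\sigma|^2$ has mean $2/3$. The data

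$$g_\varepsilon=\psi^4g_0,\qquad k_\varepsilon=\varepsilon\big(\psi^{-2}\sigma+\tfrac13\psi^4g_0\big)$$

solve the constraints if

$$8\Delta\psi=\varepsilon^2\big(\tfrac23\psi^5-|\sigma|^2\psi^{-7}\big).$$

Write $\psi=c+\varepsilon^2\chi$, with $c$ constant and $\chi$ of mean zero, and divide the equation by $\varepsilon^2$. For $\varepsilon=0$ there is a solution with $c=1$. The linearization there is

$$(\dot c,\dot\chi)\mapsto8\Delta\dot\chi-\big(\tfrac{10}3+7|\sigma|^2\big)\dot c ,$$

which is invertible. The Implicit Function Theorem and elliptic regularity give solutions with $\psi\to1$ in $C^\infty$.

By Cauchy stability [Rin09], the developments of $(g_\varepsilon,k_\varepsilon)$ induce on the original Cauchy surface solutions $z_\varepsilon$ converging to $z$. For $\varepsilon\ne0$, these developments contain a CMC Cauchy surface that is not totally geodesic. So $z_\varepsilon$ is non-exceptional by Proposition 6.1, and Theorem 4.1 applies to it. □

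## 7 Outlook

The following problems are not settled here.

- Under the CMC hypothesis, [AMM82] identifies the solution set locally with Taub's cone by a diffeomorphism. Theorem 4.1 identifies the tangent cone only, and its curves are not claimed to be twice differentiable at the singular point. When the Killing fields generate a non-compact group, cubic terms might obstruct a smooth identification.
- For $\Lambda\ge0$, Theorem 5.1 reduces the topology of the constraint set to that of the open set $\mathcal D_0$. In dimension three, one would like to compute the latter from the prime decomposition of $\Sigma$.
- For the Einstein–Yang–Mills–Higgs equations, the Gauß constraint has to be included. The charge carried by a short wave is of lower order than its energy, so the Lifting Theorem needs a refinement. Such a refinement would connect our results with the stratified reduced phase spaces of [Die19].

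## Bibliography

[AMM81] J. M. Arms, J. E. Marsden, V. Moncrief. Symmetry and bifurcations of momentum mappings. *Comm. Math. Phys.* 78 (1981).

[AMM82] J. M. Arms, J. E. Marsden, V. Moncrief. The structure of the space of solutions of Einstein's equations II: several Killing fields and the Einstein–Yang–Mills equations. *Ann. Physics* 144 (1982).

[AS96] A. A. Agrachev, A. V. Sarychev. Abnormal sub-Riemannian geodesics: Morse index and rigidity. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 13 (1996).

[Bar88] R. Bartnik. Remarks on cosmological spacetimes and constant mean curvature surfaces. *Comm. Math. Phys.* 117 (1988).

[BCS05] R. Beig, P. T. Chruściel, R. Schoen. KIDs are non-generic. *Ann. Henri Poincaré* 6 (2005).

[BD73] D. Brill, S. Deser. Instability of closed spaces in general relativity. *Comm. Math. Phys.* 32 (1973).

[Bur89] G. A. Burnett. The high-frequency limit in general relativity. *J. Math. Phys.* 30 (1989).

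[Cho69] Y. Choquet-Bruhat. Construction de solutions radiatives approchées des équations d'Einstein. *Comm. Math. Phys.* 12 (1969).

[CIP05] P. T. Chruściel, J. Isenberg, D. Pollack. Initial data engineering. *Comm. Math. Phys.* 257 (2005).

[CR22] S. Czimek, I. Rodnianski. Obstruction-free gluing for the Einstein equations. Preprint, 2022.

[Die19] T. Diez. *Normal Form of Equivariant Maps and Singular Symplectic Reduction in Infinite Dimensions with Applications to Gauge Field Theory.* Dissertation, Universität Leipzig, 2019.

[DR24] T. Diez, G. Rudolph. Symplectic reduction in infinite dimensions. arXiv:2409.05829.

[FMM80] A. E. Fischer, J. E. Marsden, V. Moncrief. The structure of the space of solutions of Einstein's equations I: one Killing field. *Ann. Inst. H. Poincaré A* 33 (1980).

[Glö24] J. Glöckle. On the space of initial values strictly satisfying the dominant energy condition. *Math. Ann.* 388 (2024).

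[HL18] C. Huneau, J. Luk. High-frequency backreaction for the Einstein equations under polarized U(1)-symmetry. *Duke Math. J.* 167 (2018).

[Isa68] R. A. Isaacson. Gravitational radiation in the limit of high frequency II. *Phys. Rev.* 166 (1968).

[Loh99] J. Lohkamp. Scalar curvature and hammocks. *Math. Ann.* 313 (1999).

[Mar12] F. C. Marques. Deforming three-manifolds with positive scalar curvature. *Ann. of Math.* 176 (2012).

[Mon75] V. Moncrief. Spacetime symmetries and linearization stability of the Einstein equations I. *J. Math. Phys.* 16 (1975).

[Mon76] V. Moncrief. Space-time symmetries and linearization stability of the Einstein equations II. *J. Math. Phys.* 17 (1976).

[MOT23] Y. Mao, S.-J. Oh, Z. Tao. Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties. Preprint, 2023.

[Nas54] J. Nash. $C^1$ isometric imbeddings. *Ann. of Math.* 60 (1954).

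[Rin09] H. Ringström. *The Cauchy Problem in General Relativity.* European Mathematical Society, 2009.

[SL91] R. Sjamaar, E. Lerman. Stratified symplectic spaces and reduction. *Ann. of Math.* 134 (1991).

[Tou23] A. Touati. High-frequency solutions to the constraint equations. *Comm. Math. Phys.* 402 (2023).
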